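\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[a4paper]{geometry}

\renewcommand{\Pr}{\mathrm{Pr}}
\newcommand{\ball}{\mathbb B}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}

\begin{document}

\title{Adaptive Confidence Sets for Densities and for White Noise:\\ Equivalence at Every Smoothness}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Honest and adaptive confidence sets are compared in density estimation and in Gaussian white noise. For H\"older densities bounded away from zero, of any smoothness $s>0$ and in any dimension $d$, the two models are shown to admit the same confidence sets, up to constant factors in radius and sample size. This holds for every submodel, functional, metric and target of adaptation, and it extends to tests and to adaptive estimators. It includes the range $s<d/2$, where Le Cam equivalence fails and a constant loss in the radius is unavoidable. The proofs rest on an identity for the law of two posterior draws in infinitely divisible experiments, and on a resampling argument that removes observations carrying little information. They also yield a form of local asymptotic normality with no restriction on dimension.
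\end{abstract}

\section{Introduction}

Whether the accuracy of an adaptive estimator can be certified from the data depends delicately on the loss and on the function classes involved. In $L^2$, honest confidence sets adapt over a window in which the smoothness at most doubles \cite{JL03,CL06,RV06}, and Bull and Nickl \cite{BN13} determined what has to be removed from the model in order to adapt further. The answers are different for confidence bands \cite{GN10,HN11,B12}, for $L^p$-losses \cite{C13} and for Wasserstein distances \cite{DR23}. Results of this kind are usually proved either for density estimation or for a Gaussian model, in the expectation that they hold for both.

For smooth densities this expectation is supported by Nussbaum's theorem \cite{N96}: on $[0,1]$, for H\"older smoothness $s>1/2$, density estimation is asymptotically equivalent in Le Cam's sense to a white noise experiment; see also \cite{BCLZ04,RSH18}. Brown and Zhang \cite{BZ98} showed that the equivalence fails at $s=1/2$, and in dimension $d$ the obstruction is present whenever $s<d/2$. For rough or multivariate densities one has therefore had to compare the two models one problem at a time. We show that, for confidence statements in any metric, the smoothness threshold plays no role.

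For $0<s\le 1$ and $0\le b\le1\le B$, let $\mathcal H=\mathcal H(s,b,B)$ be the set of probability densities $f$ on $[0,1]^d$ such that
$$b\le f\le B,\qquad |f(x)-f(y)|\le B|x-y|^s\quad\text{for all }x,y.$$
Smoother classes of densities, such as the Sobolev balls of \cite{BN13}, are subsets of some $\mathcal H(s,0,B)$. In the experiment $\mathcal D_n$ we observe $n$ i.i.d.~variables with density $f$. In the experiment $\mathcal W_n$ we observe
$$dY(x)=f(x)\,dx+n^{-1/2}dW(x),\qquad x\in[0,1]^d,$$
with $W$ a standard white noise.

An inference problem consists of a model $\mathcal P\subset\mathcal H$, a map $T$ from $\mathcal P$ into a metric space $(\mathcal M,\rho)$, and a function $r:\mathcal P\to[0,\infty]$ that prescribes the radius to be achieved at each $f$. We write $\ball(c,u)$ for closed balls in $\mathcal M$. A random ball $\ball(\hat T,\hat R)$ is \emph{honest and $r$-adaptive at levels $(\alpha,\alpha')$} if
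\begin{equation}\label{hon}
\inf_{f\in\mathcal P}\Pr_f\{\rho(\hat T,Tf)\le\hat R\}\ge1-\alpha,
\qquad
\sup_{f\in\mathcal P}\Pr_f\{\hat R>r(f)\}\le\alpha'.
\end{equation}
Adaptation to a family of submodels $\Sigma_i$ at rates $r_i$, as in \cite{BN13}, is the case $r(f)=\inf\{r_i:f\in\Sigma_i\}$.

\begin{theorem}\label{main}
Let $b>0$, $2\alpha+\alpha'<1$ and $\beta>0$. There exist $K\le300d/s$, and integers $N,n_0$ depending only on $s,d,b,B,\alpha,\alpha',\beta$, such that the following holds for all $n\ge n_0$ and all $\mathcal P,T,\rho,r$.\newline
A) If $\mathcal W_n$ admits an honest and $r$-adaptive ball at levels $(\alpha,\alpha')$, then $\mathcal D_{Nn}$ admits an honest and $Kr$-adaptive ball at levels $(\beta,\beta)$. This part also holds for $b=0$.\newline
B) If $\mathcal D_n$ admits an honest and $r$-adaptive ball at levels $(\alpha,\alpha')$, then $\mathcal W_{Nn}$ admits an honest and $Kr$-adaptive ball at levels $(\beta,\beta)$.
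\end{theorem}

Nothing is assumed about $\mathcal P$, $T$, $\rho$ or $r$. The constants do not depend on them, so all four may vary with $n$. Thus windows of adaptation, separation rates, and the self-similarity conditions under which adaptation becomes possible are the same in both models, up to constants and with no logarithmic loss. For instance, the Gaussian procedures of \cite{CL06,B12,NS16} have counterparts for densities on the part of their parameter sets that lies in $\mathcal H$. Conversely, every impossibility result for a subset of $\mathcal H$, $b>0$, need only be proved in white noise.

Constant $r$ gives the minimax theory of estimation for arbitrary functionals and metrics. The choice $\mathcal M=\{0,1\}$, $r=0$ gives the theory of testing between arbitrary composite hypotheses. Adaptive point estimation is covered by Corollary \ref{est} below.

Theorem \ref{main} cannot be proved by simulating one experiment from the other. For $s<d/2$ there are problems in which white noise attains radius $1$, while sampling cannot attain any radius below $2$, even with polynomially more observations (Proposition \ref{sharp}). We compare something weaker: the joint law of the parameter and \emph{one} draw from its posterior. By the triangle inequality, this law determines the Bayes risk in any metric up to a factor of two.

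We embed the Poisson and Gaussian experiments in a family indexed by a measure on jump sizes, and show that this joint law is governed by the moments of the measure (Lemma \ref{pair}). Lagrange interpolation then trades either experiment for the other, at the price of a few additional observations with large jumps. These carry a polynomially small share of the information, and a bounded number of resampling steps removes them (Proposition \ref{remove}).

Several ingredients have precursors. Infinitely divisible experiments are due to Le Cam \cite{LC86}. Moment matching is a standard tool for constructing priors \cite{LNS99}; here it is applied to the experiment instead. Lemma \ref{info} is a `less noisy' comparison in the sense of K\"orner and Marton \cite{KM77}, derived from the information identities of Guo, Shamai and Verd\'u \cite{GSV05,GSV08}. The pigeonhole step in Proposition \ref{remove} is that of the pinning lemma \cite{M08,RT12}. Universality with respect to the noise distribution is known for certain other quantities, among them low-degree likelihood ratios \cite{K24}, and free energies and posterior mean squared errors \cite{ZR26}. The comparison of sampling with its Poissonised version holds at every smoothness \cite{LZ07}, and we need only an elementary form of it.

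Section \ref{setting} fixes the framework, Section \ref{results} contains the remaining results, and all proofs are collected in Section \ref{proofs}.

\section{The Setting}\label{setting}

\subsection{Experiments and Procedures}

All procedures may be randomised, and the auxiliary randomisation is regarded as part of the sample space. In (\ref{hon}) we require only that the two events be measurable for each $f$, and that $\hat R$ be a random variable. We say that an experiment can be \emph{generated} from another if it is obtained by a randomisation that does not depend on the parameter. For example, two independent copies of $\mathcal W_n$ can be generated from $\mathcal W_{2n}$.

Local results will be stated on an arbitrary standard Borel probability space $(\mathcal X,\mu)$. The parameter is then a bounded function $g>-1$ with $\int g\,d\mu=0$. In $\mathcal D_n(\mu)$ we observe $n$ i.i.d.~variables with law $(1+g)\mu$. In the Gaussian shift experiment $\mathcal G_n(\mu)$ we observe
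$$h\mapsto\int hg\,d\mu+n^{-1/2}W_\mu(h),\qquad h\in L^2(\mu),$$
where $W_\mu$ is the isonormal process on $L^2(\mu)$.

\subsection{Acceptance Regions}

The following notion allows us to treat all metrics at once.

\begin{definition}\label{acc}
A \emph{system of acceptance regions of level $\alpha$} for a model $\mathcal P$ is a family of events $(A_f)_{f\in\mathcal P}$ with $\Pr_f(A_f)\ge1-\alpha$ for every $f$. Two parameters $f\ne f'$ are \emph{adjacent} if $A_f\cap A_{f'}\ne\emptyset$. We denote by $D(f,f')\in\{0,1,\dots,\infty\}$ the distance in the resulting graph.
\end{definition}

The confidence set obtained by inverting the system has $D$-diameter at most one. If $A_f=\{\rho(\hat T,Tf)\le r\}$ for an estimator $\hat T$ and a constant $r$, then $D(f,f')\le k$ implies $\rho(Tf,Tf')\le2kr$.

Suppose that the experiment carrying the $A_f$ is generated from a second one. The preimages of the $A_f$ form a system of the same level in the second experiment, and its graph has no new edges. An upper bound for the new distance is therefore also an upper bound for $D$. The same is true when $\mathcal P$ is replaced by a subset.

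\section{Transfer of Confidence Statements}\label{results}

\subsection{The Local Case}

Local asymptotic normality replaces a sample by a Gaussian shift in a neighbourhood of a fixed distribution. In Le Cam's distance this requires a bound on the complexity of the neighbourhood. Our central result shows that, for the purposes of Definition \ref{acc}, a bound on its radius suffices.

\begin{theorem}\label{local}
Let $0<a\le1$ and $k_a=2\lceil4/a\rceil+3$. There is a constant $C_a$ such that the following holds with $\varepsilon_n=C_an^{-a/8}$. Let $\Theta$ be a finite set of functions on $(\mathcal X,\mu)$ with $\int g\,d\mu=0$ and $\|g\|_\infty\le n^{-a}$. Let $(A_g)_{g\in\Theta}$ be a system of acceptance regions of level $\alpha$ in one of the experiments $\mathcal D_n(\mu)$, $\mathcal G_n(\mu)$. Then the other experiment, with any sample size at least $(1+\varepsilon_n)n$, admits an estimator $\hat g\in\Theta$ such that
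$$\max_{g\in\Theta}\Pr_g\{D(\hat g,g)>k_a\}\le2k_a\alpha+\varepsilon_n.$$
\end{theorem}

The constants depend neither on $(\mathcal X,\mu)$ nor on the cardinality or dimension of $\Theta$. The sample sizes agree to first order. In particular, sharp thresholds for consistent testing, or for exact recovery of any discrete feature of $g$, coincide in the two experiments.

\subsection{The Case of H\"older Classes}

A preliminary estimator reduces the global problem to the local one. Since the local noise variance of a sample is $f$, the bounds $b\le f\le B$ now enter the sample sizes.

\begin{theorem}\label{global}
Let $b>0$. There exist an integer $k\le150d/s$ and a sequence $\varepsilon_n\to0$, depending only on $s,d,b,B$, with the following property. Let $\mathcal P\subset\mathcal H$, and let $(A_f)_{f\in\mathcal P}$ be a system of acceptance regions of level $\alpha$ in $\mathcal W_n$, respectively in $\mathcal D_n$. Then the experiment $\mathcal D_m$ with $m\ge(1+\varepsilon_n)Bn$, respectively $\mathcal W_m$ with $m\ge(1+\varepsilon_n)n/b$, admits an estimator $\hat f$ with finitely many values in $\mathcal P$ such that
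$$\sup_{f\in\mathcal P}\Pr_f\{D(\hat f,f)>k\}\le2k\alpha+\varepsilon_n.$$
\end{theorem}

Theorem \ref{main} is deduced from this result by a suitable choice of $A_f$. Some care is needed, because $r$ may be far larger at a neighbour of $f$ than at $f$ itself; this is the typical situation in adaptation problems.

An adaptive estimator need not report its own accuracy, so Theorem \ref{main} does not apply to it directly. It does, however, always provide an honest confidence ball for a nearby surrogate of $Tf$. This gives the following result.

\begin{corollary}\label{est}
Let $b>0$, $\alpha<1/2$ and $\beta>0$, and let $K$ be as in Theorem \ref{main}. There exist $N,n_0$, depending only on $s,d,b,B,\alpha,\beta$, such that the following holds for all $n\ge n_0$, all separable $\mathcal M$, and all $\mathcal P,T,r$ with $\inf_{\mathcal P}r>0$. If one of $\mathcal D_n$, $\mathcal W_n$ admits an estimator with
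$$\sup_{f\in\mathcal P}\Pr_f\{\rho(\hat T,Tf)>r(f)\}\le\alpha,$$
then the other experiment, with sample size $Nn$, admits an estimator with
$$\sup_{f\in\mathcal P}\Pr_f\{\rho(\hat T,Tf)>(6K+3)r(f)\}\le\beta.$$
\end{corollary}

Hence the price of adaptation for point estimators, logarithmic or otherwise, is also the same in both models.

\subsection{Limits of the Equivalence}\label{limits}

The constant loss in the radius cannot be removed. The following example is a version of the one in \cite{BZ98}.

\begin{proposition}\label{sharp}
Let $s<d/2$ and $b<1<B$. There exist $\kappa>0$, finite models $\mathcal P_n\subset\mathcal H$ and metric spaces $(\mathcal M_n,\rho)$ containing $\mathcal P_n$ such that, as $n\to\infty$,\newline
i) some estimator in $\mathcal W_n$ satisfies $\max_{f\in\mathcal P_n}\Pr_f\{\rho(\hat T,f)>1\}\to0$, and\newline
ii) every estimator in $\mathcal D_m$, $m\le n^{1+\kappa}$, satisfies $\max_{f\in\mathcal P_n}\Pr_f\{\rho(\hat T,f)\ge2\}\to1$.
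\end{proposition}

The condition $b>0$ is needed in Theorem \ref{main}B. A density that vanishes on half of the cube can be distinguished in $\mathcal D_n$ from a perturbation that puts mass of order $1/n$ there, whereas in $\mathcal W_{Nn}$ it cannot. Compare \cite{RSH19}.

It also matters that the drift of $\mathcal W_n$ is $f$, and not $\sqrt f$ as in \cite{N96}. Take the alternatives $f_\sigma$ of Section \ref{psharp}, made of $J$ bumps of height $h\asymp J^{-s/d}$. With drift $\sqrt f$, the single statistic $\int dY$ separates them from $f=1$ once $nh^4\to\infty$. In $\mathcal D_{Nn}$, the usual $\chi^2$-bound rules out such a test when $nh^2=o(\sqrt J)$. For $s<d/4$ both conditions can hold at once. A similar phenomenon in regression was observed in \cite{ES96}.

Smoothness is used only for a compactness argument and to estimate $f$ uniformly at some polynomial rate. We do not know whether Theorem \ref{main} holds for the class of all densities with $b\le f\le B$, nor whether $K$ can be chosen independently of $d/s$. Our procedures come from the minimax theorem, and we make no claim about their computability.

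\section{Proofs}\label{proofs}

\subsection{Some Infinitely Divisible Experiments}\label{levy}

Let $\Theta$ be a finite set of functions on $(\mathcal X,\mu)$ with $\int g\,d\mu=0$ and $\|g\|_\infty\le\delta$. Call $\eta$ \emph{admissible} if $0\le\eta\le1/(2\delta)$, and write $e_\eta$ for the unit mass at $\eta$. For $t\ge0$ define an experiment $\mathcal L(te_\eta)$ as follows.
\begin{itemize}
\item If $\eta>0$, we observe a Poisson process with intensity $t\eta^{-2}(1+\eta g)\mu$.
\item If $\eta=0$, we observe $Y(h)=t\int hg\,d\mu+\sqrt t\,W_\mu(h)$, $h\in L^2(\mu)$.
\end{itemize}
Thus $\mathcal L(te_1)$ is the Poissonised form of $\mathcal D_t(\mu)$, and $\mathcal L(te_0)$ is $\mathcal G_t(\mu)$.

For a measure $\nu=\sum_jt_je_{\eta_j}$ with finitely many admissible atoms and total mass $|\nu|$, let $\mathcal L(\nu)$ consist of independent observations from the $\mathcal L(t_je_{\eta_j})$. By sufficiency, independent observations from $\mathcal L(\nu)$ and $\mathcal L(\nu')$ can be generated from $\mathcal L(\nu+\nu')$.

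Let $E_0$ denote expectation under $g=0$, and let $\ell^\nu_g$ be the likelihood ratio of $g$ against $0$. It is a product of independent factors, of the form $\prod_x(1+\eta g(x))$ over the points of the process if $\eta>0$, and $\exp\{Y(g)-\frac t2\int g^2d\mu\}$ if $\eta=0$.

Take a finite index set with labels $g_i\in\Theta$, put $v(x)=(g_i(x))_i$, and let $w$ be a vector with positive entries. Products of vectors are taken coordinatewise, $|w|=\sum_iw_i$, and $\ell^\nu=(\ell^\nu_{g_i})_i$. Under $g=0$, the process $t\mapsto w\ell^{te_\eta}$ is Markov, with generator
\begin{align*}
\mathcal A_\eta F(w)&=\eta^{-2}\int\big\{F(w+\eta wv(x))-F(w)-\eta F'(w)[wv(x)]\big\}\,\mu(dx),\qquad\eta>0,\\
\mathcal A_0F(w)&=\tfrac12\int F''(w)[wv(x),wv(x)]\,\mu(dx)=\lim_{\eta\to0}\mathcal A_\eta F(w).
\end{align*}
The functions $F$ used below are smooth and, together with their derivatives, grow at most polynomially in $w_i^{\pm1}$. The variables $(\ell^\nu_g)^{\pm1}$ have moments of all orders, locally uniformly in the masses $t_j$.

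Dynkin's formula, applied to one factor at a time, therefore shows that $E_0F(w\ell^\nu)$ has continuous partial derivatives $E_0\mathcal A_{\eta_j}F(w\ell^\nu)$ with respect to the $t_j$. With $\nu_u=(1-u)\nu_0+u\nu_1$ we obtain
\begin{equation}\label{interp}
E_0F(w\ell^{\nu_1})-E_0F(w\ell^{\nu_0})
=\int_0^1E_0\int\mathcal A_\eta F(w\ell^{\nu_u})\,(\nu_1-\nu_0)(d\eta)\,du.
\end{equation}

Let $\theta$ be drawn from a prior $\pi$ on $\Theta$, and let $\theta'$ be drawn from the posterior given an observation from $\mathcal L(\nu)$. Write $\Gamma_\nu$ for the law of $(\theta,\theta')$.

\begin{lemma}\label{pair}
Let $\nu_0,\nu_1$ be finitely supported in $[0,\Lambda]$, where $\Lambda\delta\le1/2$, and suppose they have the same moments of orders $0,\dots,L-1$. Then, for every prior,
$$\sum_{g,g'}|\Gamma_{\nu_1}(g,g')-\Gamma_{\nu_0}(g,g')|\le4|\nu_0|\,\delta^2(\Lambda\delta)^L.$$
\end{lemma}

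\begin{proof}
Use the support of $\pi$ as index set. By Bayes' formula,
$$\Gamma_\nu(g,g')=E_0F_{gg'}(\pi\ell^\nu),\qquad F_{gg'}(w)=\frac{w_gw_{g'}}{|w|}.$$
Put $p=w/|w|$ and $m=\sum_gp_gg$, so that $|m|\le\delta$. Replacing $w$ by $w+\eta wv(x)$ multiplies $F_{gg'}$ by the value at $x$ of
$$\frac{(1+\eta g)(1+\eta g')}{1+\eta m}=1+\eta(g+g'-m)+\eta^2\,\frac{(g-m)(g'-m)}{1+\eta m}.$$
Consequently, for every admissible $\eta$, including $\eta=0$,
\begin{equation}\label{key}
\mathcal A_\eta F_{gg'}(w)=|w|\,p_gp_{g'}\int\frac{(g-m)(g'-m)}{1+\eta m}\,d\mu.
\end{equation}
The jump size enters (\ref{key}) only through $(1+\eta m)^{-1}$. Since the moments agree,
$$\left|\int\frac{(\nu_1-\nu_0)(d\eta)}{1+\eta m}\right|
=\left|\int\frac{(-\eta m)^L}{1+\eta m}\,(\nu_1-\nu_0)(d\eta)\right|\le4|\nu_0|(\Lambda\delta)^L.$$
Moreover $\sum_{g,g'}p_gp_{g'}|g-m||g'-m|\le\delta^2$ pointwise, and $E_0|\pi\ell^{\nu_u}|=1$. Inserting these bounds in (\ref{interp}) proves the lemma.
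\end{proof}

We write $I$ for mutual information, in nats.

\begin{lemma}\label{info}
Let $(U,\theta)$ take finitely many values, with $\theta\in\Theta$. Let $X_\nu$ be an observation from $\mathcal L(\nu)$ with parameter $\theta$, conditionally independent of $U$ given $\theta$. Then $I(U;X_\nu)\le|\nu|\delta^2$, and
$$I(U;X_{\nu_0})\le I(U;X_{\nu_1})\qquad\text{whenever}\quad|\nu_1|\ge3|\nu_0|.$$
\end{lemma}

\begin{proof}
Use as indices the pairs $(u,g)$ of positive probability, labelled by $g$. For a positive vector $w$ put $w_u=\sum_gw_{ug}$ and $F(w)=\sum_uw_u\log(w_u/|w|)$. When $w$ is the law of $(U,\theta)$, the quantity $-E_0F(w\ell^\nu)$ is the conditional entropy of $U$ given $X_\nu$.

For general $w$, let $p_u=w_u/|w|$, $m_u=\sum_gw_{ug}g/w_u$ and $m=\sum_up_um_u$. Applying the generator to $w_u\log w_u$ and to $|w|\log|w|$ gives
$$\mathcal A_\eta F(w)=|w|\int\Big\{\sum_up_u\phi_\eta(m_u)-\phi_\eta(m)\Big\}d\mu,$$
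where $\phi_\eta(y)=\eta^{-2}\{(1+\eta y)\log(1+\eta y)-\eta y\}$ and $\phi_0(y)=y^2/2$.

On $[-\delta,\delta]$ we have $\phi_\eta''(y)=(1+\eta y)^{-1}\in[2/3,2]$. The integrand therefore lies between $S/3$ and $S$, where $S=\sum_up_u(m_u-m)^2\le\delta^2$ does not depend on $\eta$. Both claims now follow from (\ref{interp}), the first by comparing $\nu$ with the zero measure.
\end{proof}

\subsection{A General Method for Removing a Small Experiment}

We keep the setting of Section \ref{levy}, and let $D$ be the distance in any graph on $\Theta$. The next result dispenses with observations from $\mathcal L(\lambda)$, whatever their jump sizes, in return for observations of any one prescribed type.

\begin{proposition}\label{remove}
Let $\theta\sim\pi$, and let $Z_1$ be any observation. Let $V$ be an observation from $\mathcal L(\lambda)$, conditionally independent of $Z_1$ given $\theta$. Suppose that a draw $\theta'$ from the posterior given $(Z_1,V)$ satisfies
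$$\Pr\{D(\theta,\theta')>1\}\le\gamma.$$
Let $\eta$ be admissible, and let $M,\tau\ge1$ be integers. Then there is an estimator $\hat\theta$, based on $Z_1$ and a conditionally independent observation from $\mathcal L(3(\tau-1)M|\lambda|e_\eta)$, such that
$$\Pr\{D(\hat\theta,\theta)>2\tau-1\}\le(2\tau-1)\gamma+\big(|\lambda|\delta^2M^{1-\tau}\big)^{1/2}.$$
\end{proposition}

The idea is to start from $\theta'$, which is close to $\theta$ but depends on the unavailable observation $V$, and to resample it repeatedly. Each round moves it by at most two steps, and divides by $M$ the information it carries beyond the available data.

\begin{proof}
Call an observation from $\mathcal L(3|\lambda|e_\eta)$ a \emph{block}. For $i=1,\dots,\tau$ we construct data $Z_i$, consisting of $Z_1$ and at most $(i-1)M$ blocks, and a random element $U_i$ of $\Theta$, such that
\begin{equation}\label{ind}
I(U_i;\theta\mid Z_i)\le|\lambda|\delta^2M^{1-i},
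\qquad
\Pr\{D(U_i,\theta)>2i-1\}\le(2i-1)\gamma.
\end{equation}
For $i=1$ take $U_1=\theta'$. Data processing and Lemma \ref{info}, applied conditionally on $Z_1$, give $I(U_1;\theta\mid Z_1)\le I(V;\theta\mid Z_1)\le|\lambda|\delta^2$.

Suppose that $(Z_i,U_i)$ has been constructed. Take blocks $G_1,\dots,G_M$ and an observation $V'$ from $\mathcal L(\lambda)$. Given $\theta$, let them be independent of each other and of everything constructed so far. By the chain rule and data processing,
$$\sum_{j=1}^MI(U_i;G_j\mid Z_i,G_1,\dots,G_{j-1})\le I(U_i;\theta\mid Z_i).$$
Let $j$ be the nonrandom index of a smallest term, and put $Z_{i+1}=(Z_i,G_1,\dots,G_{j-1})$. Lemma \ref{info}, applied conditionally on $Z_{i+1}$, yields
\begin{equation}\label{gain}
I(U_i;V'\mid Z_{i+1})\le I(U_i;G_j\mid Z_{i+1})\le M^{-1}I(U_i;\theta\mid Z_i).
\end{equation}

Using fresh independent randomisations, draw $U_{i+1}$ from the conditional law of $U_i$ given $(Z_{i+1},V')$, and draw $\theta''$ from the posterior of $\theta$ given $(Z_1,V')$. Since $Z_1$ is part of $Z_{i+1}$,
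\begin{equation}\label{swap}
(Z_{i+1},V',U_{i+1},\theta'')\overset{d}{=}(Z_{i+1},V',U_i,\theta''),
\qquad
(\theta,\theta'')\overset{d}{=}(\theta,\theta').
\end{equation}
Given $Z_{i+1}$, the variable $U_{i+1}$ depends on $\theta$ only through $V'$. Hence
$$I(U_{i+1};\theta\mid Z_{i+1})\le I(U_{i+1};V'\mid Z_{i+1})=I(U_i;V'\mid Z_{i+1}),$$
and (\ref{gain}) gives the first half of (\ref{ind}) for $i+1$. By (\ref{swap}) and the triangle inequality,
$$\Pr\{D(U_{i+1},\theta'')>2i\}=\Pr\{D(U_i,\theta'')>2i\}\le(2i-1)\gamma+\gamma.$$
One more use of the triangle inequality gives $\Pr\{D(U_{i+1},\theta)>2i+1\}\le(2i+1)\gamma$. This completes the induction.

Finally, draw $\hat\theta$ from the conditional law of $U_\tau$ given $Z_\tau$. This estimator uses only $Z_1$ and at most $(\tau-1)M$ blocks; the observations from $\mathcal L(\lambda)$ have served only in the analysis. By Pinsker's inequality, the laws of $(\hat\theta,\theta)$ and $(U_\tau,\theta)$ differ in total variation by at most $I(U_\tau;\theta\mid Z_\tau)^{1/2}$. The result follows from (\ref{ind}).
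\end{proof}

\subsection{Proof of Theorem \ref{local}}

\begin{proof}
Throughout, $C$ denotes constants depending only on $a$. By increasing $C_a$ we may assume that $n$ is large. Put $\delta=n^{-a}$. Let $(\eta_0,\eta_1)=(1,0)$ if the given system lives in $\mathcal D_n(\mu)$, and $(\eta_0,\eta_1)=(0,1)$ otherwise.

1) \emph{Poissonisation.} Let $t=n+n^{2/3}$. By Chebyshev's inequality, the process observed in $\mathcal L(te_1)$ has at least $n$ points with probability at least $1-2n^{-1/3}$. On this event, $n$ of its points chosen at random form a sample from $\mathcal D_n(\mu)$. Also, $\mathcal G_n(\mu)$ can be generated from $\mathcal L(te_0)$. In either case we obtain a system of level $\alpha_1=\alpha+2n^{-1/3}$ in $\mathcal L(te_{\eta_0})$ whose graph has no new edges. We denote it again by $(A_g)$.

2) \emph{Matching moments.} Let $L=\lceil2/a\rceil$ and
$$z_j=\eta_1+jn^{a/2},\qquad j=0,\dots,L-1.$$
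These points, and $\eta_0$, lie in $[0,\Lambda]$ for $\Lambda=Ln^{a/2}$. For large $n$ we have $\Lambda\delta=Ln^{-a/2}\le1/2$. Every polynomial $q$ of degree less than $L$ satisfies Lagrange's formula
$$q(\eta_0)=\sum_{j=0}^{L-1}c_jq(z_j),\qquad
c_j=\prod_{\substack{0\le i<L\\ i\ne j}}\frac{x-i}{j-i},\qquad x=(\eta_0-\eta_1)n^{-a/2}.$$
The $c_j$ are fixed polynomials in $x$, equal to $1\{j=0\}$ at $x=0$. Therefore
$$|c_0-1|+\sum_{j\ge1}|c_j|\le Cn^{-a/2}.$$
Writing $c_j^\pm$ for positive and negative parts, define
$$\nu_0=te_{\eta_0}+t\sum_{j\ge1}c_j^-e_{z_j},\qquad
\lambda=t\sum_{j\ge1}c_j^+e_{z_j},\qquad
\nu_1=tc_0e_{\eta_1}+\lambda.$$
Then $\nu_0$ and $\nu_1$ are positive measures with the same moments of orders $0,\dots,L-1$. Moreover $|\nu_0|\le Cn$ and $|\lambda|\le Cn^{1-a/2}$. Since $n^{1-aL/2}\le1$, Lemma \ref{pair} shows that, for every prior,
\begin{equation}\label{close}
\sum_{g,g'}|\Gamma_{\nu_1}(g,g')-\Gamma_{\nu_0}(g,g')|\le Cn^{-2a}.
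\end{equation}

3) \emph{Posterior draws are adjacent.} Fix a prior $\pi$. The experiment $\mathcal L(\nu_0)$ contains $\mathcal L(te_{\eta_0})$, so the $A_g$ are events in its sample space. Auxiliary randomisation does not affect the posterior. If $X$ is the observation and $\theta'$ a posterior draw, then $(X,\theta)$ and $(X,\theta')$ have the same law. Hence $X\in A_\theta\cap A_{\theta'}$ with probability at least $1-2\alpha_1$, and on this event $D(\theta,\theta')\le1$. By (\ref{close}),
$$\Gamma_{\nu_1}\{D>1\}\le\gamma:=2\alpha_1+Cn^{-2a}.$$

4) \emph{Removing $\lambda$.} Apply Proposition \ref{remove} with $Z_1$ an observation from $\mathcal L(tc_0e_{\eta_1})$, and with
$$\eta=\eta_1,\qquad M=\lceil n^{a/4}\rceil,\qquad\tau=\lceil4/a\rceil+2.$$
Then $2\tau-1=k_a$ and $|\lambda|\delta^2M^{1-\tau}\le Cn^{-a/4}$. The resulting estimator is based on $\mathcal L(t'e_{\eta_1})$, where
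$$t'=tc_0+3(\tau-1)M|\lambda|\le n+Cn^{1-a/4},$$
and it satisfies
\begin{equation}\label{bayes}
\Pr\{D(\hat\theta,\theta)>k_a\}\le2k_a\alpha+Cn^{-a/8}.
\end{equation}

Neither $t'$ nor this bound depends on $\pi$. For a finite parameter set and a finite action set, the minimax risk over randomised rules is attained and equals the largest Bayes risk \cite[Chapter 2]{LC86}. So a single estimator satisfies (\ref{bayes}) under every $g\in\Theta$.

If $\eta_1=0$ the proof is complete. If $\eta_1=1$, then $\mathcal L(t'e_1)$ can be generated from $\lceil t'+t'^{2/3}\rceil$ i.i.d.~observations by drawing a Poisson sample size, except on an event of probability at most $t'^{-1/3}$. Both corrections are absorbed in $\varepsilon_n$.
\end{proof}

\subsection{Proof of Theorem \ref{global}}

\begin{proof}
Let $a=s/(17d)$ and $k=k_a+1\le8/a+6\le150d/s$. We may assume that $\alpha<1/3$ and that $n$ is large. Constants now depend on $s,d,b,B$. We call the experiment that carries the $A_f$ the source, and the other one the target. All sample sizes used below are $O(n)$.

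1) \emph{Reduction to a finite model.} By the Arzel\`a--Ascoli theorem there is a finite set $\mathcal P_0\subset\mathcal P$ such that every $f\in\mathcal P$ has some $f^*\in\mathcal P_0$ with $\|f-f^*\|_\infty\le n^{-2}$. In both experiments, the laws under $f$ and $f^*$ are within $O(1/n)$ in total variation. In the source this gives
$$\Pr_f(A_f\cap A_{f^*})\ge1-2\alpha-O(1/n)>0,$$
so that $D(f,f^*)\le1$. It therefore suffices to prove the theorem for $f\in\mathcal P_0$, with $k_a$ in place of $k$.

2) \emph{Localisation.} Split off an independent part of the target experiment with sample size $\lceil\sqrt n\rceil$. Divide $[0,1]^d$ into $q^d$ equal cubes, $q=\lceil n^{1/(16d)}\rceil$. In either model, the average of $f$ over each cube has an unbiased estimator with variance at most $Bq^dn^{-1/2}$.

By Chebyshev's inequality and a union bound, all these estimators have error at most $n^{-1/16}$, except with probability $Bq^{2d}n^{-3/8}=O(n^{-1/4})$. The resulting histogram is then within $O(n^{-s/(16d)})$ of $f$ in supremum norm. Let $\tilde f$ be an element of $\mathcal P_0$ closest to it. Since $\tilde f\ge b$ and $a<s/(16d)$,
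\begin{equation}\label{pilot}
\min_{f\in\mathcal P_0}\Pr_f\big\{\|f/\tilde f-1\|_\infty\le(2Bn)^{-a}\big\}\ge1-O(n^{-1/4}).
\end{equation}

3) \emph{The local problems.} For $f_0\in\mathcal P_0$ put $\mu=f_0\,dx$ and
$$\Theta(f_0)=\big\{g=f/f_0-1:\ f\in\mathcal P_0,\ \|g\|_\infty\le(2Bn)^{-a}\big\}.$$
On this set $\mathcal D_n(\mu)$ is $\mathcal D_n$, and $\mathcal G_t(\mu)$ amounts to observing $f\,dx+(f_0/t)^{1/2}dW$. As $b\le f_0\le B$, adding independent noise generates $\mathcal W_n$ from $\mathcal G_{\lceil Bn\rceil}(\mu)$, and $\mathcal G_t(\mu)$ from $\mathcal W_{t/b}$.

If the source is $\mathcal W_n$, apply Theorem \ref{local} to the preimages of the $A_f$ in $\mathcal G_{\lceil Bn\rceil}(\mu)$. If the source is $\mathcal D_n$, apply it directly. In either case we obtain an estimator $\hat f_{f_0}\in\mathcal P_0$ in the target experiment, with sample size $(1+o(1))Bn$ or $(1+o(1))n/b$ respectively, such that
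$$\Pr_f\{D(\hat f_{f_0},f)>k_a\}\le2k_a\alpha+o(1)\qquad\text{whenever }f/f_0-1\in\Theta(f_0).$$
The $o(1)$ terms are uniform in $f$, $f_0$, $\mathcal P$ and the system.

Compute these estimators from the part of the data not used in Step 2, and set $\hat f=\hat f_{\tilde f}$. The theorem follows from (\ref{pilot}) by conditioning on $\tilde f$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

\begin{proof}
Assume first that $b>0$; we prove both parts together. Let $k$ be as in Theorem \ref{global} and $K=2k$. Choose $\gamma>0$ so small that
$$p:=2\alpha+4\gamma\quad\text{satisfies}\quad p+4k\gamma<1-\alpha',$$
and then an integer $m$ with $3e^{-2m\gamma^2}\le\beta/(4k)$.

For the given ball $\ball(\hat T,\hat R)$, define
$$F_f(u)=\Pr_f\{\hat R\le u\},\qquad u_f(v)=\inf\{u\in[0,\infty]:F_f(u)\ge v\}.$$
By (\ref{hon}) we have $u_f(v)\le r(f)$ for all $v\le1-\alpha'$.

With sample size $mn$ we can generate $m$ independent copies of the ball. Let $\hat F$ be the empirical distribution function of their radii. Let $A_f$ be the event that
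$$\|\hat F-F_f\|_\infty\le\gamma,\qquad\text{and at most }(\alpha+\gamma)m\text{ of the balls miss }Tf.$$
The Dvoretzky--Kiefer--Wolfowitz inequality \cite{M90} bounds the probability that the first condition fails by $2e^{-2m\gamma^2}$. Hoeffding's inequality bounds that of the second by $e^{-2m\gamma^2}$. So $(A_f)$ is a system of level $\beta/(4k)$.

Let $f$ and $f'$ be adjacent, and consider an outcome in $A_f\cap A_{f'}$. At least $(p-\gamma)m=(2\alpha+3\gamma)m$ of the balls have radius at most $u_f(p)$. At most $(2\alpha+2\gamma)m$ of them miss $Tf$ or $Tf'$. Hence some ball of radius at most $u_f(p)$ contains both points, and we conclude that
\begin{equation}\label{adj}
\|F_f-F_{f'}\|_\infty\le2\gamma,\qquad\rho(Tf,Tf')\le2u_f(p).
\end{equation}

Let $N=\lceil2m\max(B,1/b)\rceil$. For $n\ge n_0$, Theorem \ref{global} provides an estimator $\hat f$ in the other experiment, with sample size $Nn$, such that $D(\hat f,f)\le k$ with probability at least $1-\beta$. We report the ball
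$$\ball\big(T\hat f,\;K\,u_{\hat f}(p+2k\gamma)\big).$$
Suppose that $D(\hat f,f)\le k$, and take a path $\hat f=f_0,f_1,\dots,f_j=f$ with $j\le k$. The first part of (\ref{adj}) gives $\|F_{f_i}-F_{\hat f}\|_\infty\le2k\gamma$ for every $i$. Therefore
$$u_{f_i}(p)\le u_{\hat f}(p+2k\gamma)\le u_f(p+4k\gamma)\le r(f).$$
Summing the second part of (\ref{adj}) along the path shows that the reported ball contains $Tf$. The last display shows that its radius is at most $Kr(f)$.

It remains to prove Part A for $b=0$. Reparametrise by $\bar f=(1+f)/2\in\mathcal H(s,1/2,B)$. The experiment $\mathcal W_n$ for $f$ is equivalent to $\mathcal W_{4n}$ for $\bar f$. A sample from $\bar f$ is generated from a sample from $f$ by replacing each point, with probability $1/2$, by a uniform one. The case already proved therefore applies.
\end{proof}

\subsection{Proof of Corollary \ref{est}}

\begin{proof}
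We may discard those $f$ for which $r(f)=\infty$. Let $r_0=\inf_{\mathcal P}r>0$, and let $Q_f$ be the law of the given estimator. Put
$$u(f)=\inf\{u\ge r_0:\ Q_f(\ball(c,u))>1/2\text{ for some }c\in\mathcal M\}\le r(f),$$
and choose $c_f$ with $Q_f(\ball(c_f,2u(f)))>1/2$. Two balls of mass greater than $1/2$ intersect, so $\rho(c_f,Tf)\le3r(f)$. We construct an honest confidence ball for the functional $f\mapsto c_f$.

Let $\gamma=(1/2-\alpha)/2$, and take $m$ independent copies $\hat T_1,\dots,\hat T_m$ of the estimator. Let $\hat u$ be the smallest $u\ge r_0$ for which some ball $\ball(\hat T_i,u)$ contains at least $(1/2+\gamma)m$ of the copies. Let $\hat c$ be the centre of such a ball.

Apply Hoeffding's inequality, and the Dvoretzky--Kiefer--Wolfowitz inequality conditionally on each $\hat T_i$. For $m$ large enough, depending only on $\alpha$, the following two statements hold together with probability at least $3/4$:
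\begin{itemize}
\item at least $(1/2+\gamma)m$ of the copies lie in $\ball(Tf,r(f))$;
\item for all $i$ and $u$, the proportion of copies in $\ball(\hat T_i,u)$ differs from $Q_f(\ball(\hat T_i,u))$ by less than $\gamma$.
\end{itemize}
The first gives $\hat u\le2r(f)$. The second gives $Q_f(\ball(\hat c,\hat u))>1/2$. It follows that $\hat u\ge u(f)$, and that $\rho(\hat c,c_f)\le\hat u+2u(f)\le3\hat u$.

Thus $\ball(\hat c,3\hat u)$ is an honest and $6r$-adaptive ball for $c_f$ at levels $(1/4,1/4)$. Apply Theorem \ref{main} with $\beta/2$ in place of $\beta$. With probability at least $1-\beta$, the centre of the resulting ball is within $6Kr(f)$ of $c_f$, and hence within $(6K+3)r(f)$ of $Tf$.
\end{proof}

\subsection{Proof of Proposition \ref{sharp}}\label{psharp}

\begin{proof}
Choose $\kappa>0$ with $(1+4\kappa)2s/d<1$, and divide $[0,1]^d$ into $J\asymp n^{1+4\kappa}$ equal cubes. Let $\psi\ne0$ be a smooth function with compact support in $(0,1)^d$ and $\int\psi=0$. Let $\psi_j$ be its translated and dilated copy, of the same height, on the $j$th cube. For $h=cJ^{-s/d}$ with $c>0$ small, the functions
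$$f_\sigma=1+h\sum_{j=1}^J\sigma_j\psi_j,\qquad\sigma\in\{-1,1\}^J,$$
belong to $\mathcal H$, and they form $\mathcal P_n$. By the choice of $\kappa$ we have $nh^2\to\infty$.

In $\mathcal W_n$ put $y_j=\operatorname{sign}\int\psi_j\,dY$. The variables $\sigma_jy_j$ are independent. Since $h\sqrt{n/J}\to0$, their means are at least $2c'h\sqrt{n/J}$ for some $c'>0$. Let $\zeta=c'h\sqrt{nJ}$, so that $\zeta/\sqrt J\to\infty$. By Chebyshev's inequality, $\langle\sigma,y\rangle\ge\zeta$ with probability tending to one, uniformly in $\sigma$.

Let $\mathcal M_n$ be the disjoint union of $\mathcal P_n$ and $\{-1,1\}^J$. Put $\rho(f_\sigma,y)=1$ if $\langle\sigma,y\rangle\ge\zeta$, and let all other pairs of distinct points be at distance $2$. This is a metric, because all its nonzero values lie in $\{1,2\}$. The estimator $y$ satisfies i).

In $\mathcal D_m$, give $\sigma$ the uniform prior, and let $m_j$ be the number of observations in the $j$th cube. The likelihood factorises over the cubes, so the $\sigma_j$ are independent a posteriori. Their log-odds, and hence their means, are $O(hm_j)$.

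For any data-dependent $y$, the variable $\langle\sigma,y\rangle$ therefore has posterior mean $O(hm)$ and posterior variance at most $J$. Since $hm\le hn^{1+\kappa}=o(\zeta)$, the posterior probability that $\rho(f_\sigma,y)=1$ tends to zero, uniformly in $y$ and in the data. Finally, at least $J-m$ cubes are empty, so no single $f_\sigma$ has posterior probability greater than $2^{m-J}\to0$. This proves ii).
\end{proof}

\end{document}
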